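\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Linear growth of trace field degrees under hyperbolic Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the trace field degree of a long Dehn filling of a $k$-cusped hyperbolic $3$-manifold is at least a constant times the largest filling coefficient. Even for $k=1$, this was known only under Lehmer's conjecture. It follows that a hyperbolic $3$-manifold of bounded volume and trace field degree $d$ has systole at least a constant times $d^{-2}$. We also show that the number of such manifolds of degree at most $d$ is at most $d^2$ times a power of $\log d$. All three exponents are optimal.
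\end{abstract}
\maketitle

\section{Introduction}

In \cite{J1,J2}, B. Jeon proved that a bound on the volume and on the trace field degree leaves only finitely many hyperbolic $3$-manifolds.\footnote{All manifolds are orientable, complete and of finite volume. We write $\deg N$ for the degree of the trace field of $N$. Our results also hold for the invariant trace field; see (iii) in Section \ref{key}.} He deduced this from the following theorem, whose proof adapts work of P. Habegger \cite{Hab}.

\begin{theorem}[\cite{J2}]\label{jeon}
Let $M$ be a $k$-cusped hyperbolic $3$-manifold. The Dehn filling points in a small neighborhood of the complete structure on the holonomy variety of $M$ have bounded height.
\end{theorem}

The natural next question is how fast the degree grows. Let $M(s)$ be the filling with coefficients $s=(s_1,\dots,s_k)$, where $s_i=(p_i,q_i)$ is a coprime pair, or $s_i=\infty$ if the cusp is left unfilled. Let $S$ be the largest Euclidean norm $|s_i|$ among the filled cusps. Theorem \ref{jeon} shows that the holonomy of one core geodesic has height $O(1/S)$. Dobrowolski's theorem \cite{Dob} then gives $\deg M(s)\gg S(\log\log S/\log S)^3$, and Lehmer's conjecture would give $\deg M(s)\gg S$. The closest earlier result is due to S. Garoufalidis and Jeon.

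\begin{theorem}[\cite{GJ}]\label{gj}
Assume Lehmer's conjecture. If $M$ has one cusp, then $C^{-1}S\le\deg M(s)\le CS$ for some $C=C(M)$.
\end{theorem}

They also obtain this unconditionally when $p/q$ is confined to suitable sectors, using V. Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite{Dim}. For general slopes, some conjugates of the core holonomy may be too far from the unit circle for Dimitrov's theorem to suffice.

Our main theorem gives the linear bound unconditionally, for any number of cusps.

\begin{theorem}\label{main}
Let $M$ be a $k$-cusped hyperbolic $3$-manifold. There are $S_0,C>0$ such that, whenever $|s_i|\ge S_0$ for every filled cusp,
\[
\deg M(s)\ge C^{-1}\max_{s_i\ne\infty}|s_i|.
\]
\end{theorem}

B\'ezout's theorem gives $\deg M(s)\ll\prod_{s_i\neq\infty}|s_i|$. Letting one coefficient vary, we see that Theorem \ref{main} is optimal up to the constant for every $M$. In particular, Theorem \ref{gj} holds without Lehmer's conjecture. The J\o rgensen--Thurston theory gives an intrinsic form of the result.

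\begin{corollary}\label{sys}
For each $\mathcal V>0$ there is $C>0$ such that every closed geodesic in a hyperbolic $3$-manifold $N$ of volume at most $\mathcal V$ has length at least $C^{-1}(\deg N)^{-2}$.
\end{corollary}

One step of the proof also determines the growth exponent in Jeon's finiteness theorem.

\begin{theorem}\label{count}
Let $\mathcal V$ be at least the volume $2.0298\ldots$ of the figure-eight knot complement. Let $\mathcal N(\mathcal V,d)$ be the number of hyperbolic $3$-manifolds of volume at most $\mathcal V$ and trace field degree at most $d$. There is $C=C(\mathcal V)$ such that, for all large $d$,
\[
C^{-1}d^2\le\mathcal N(\mathcal V,d)\le d^2(\log d)^C.
\]
\end{theorem}

Let $t$ be the core holonomy at the cusp with the largest coefficient. Theorem \ref{jeon} bounds the mean of $S\log^+|t|$ over the conjugates of $t$. We show that Dimitrov's method gives a linear degree bound as soon as the \emph{mean square} is bounded. To bound the mean square, we place the Dehn filling point on a curve of small degree and compare the average over its conjugates with an integral along that curve. The Neumann--Zagier symplectic relation then bounds the integral independently of the curve.

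Section \ref{key} recalls the facts we need and proves three key lemmas. Theorem \ref{main} is proved in Section \ref{proof}, and Corollary \ref{sys} and Theorem \ref{count} in Section \ref{last}.

\section{Key Lemmas}\label{key}

Implied constants depend only on $M$ unless we say otherwise. We write $h$ for the absolute logarithmic Weil height; the height of a point is the sum of the heights of its coordinates. Brackets $\langle\,\cdot\,\rangle$ denote the average over Galois conjugates, and $a_+=\max(a,0)$.

\subsection{The holonomy variety}
Fix an ideal triangulation of $M$ with $n$ tetrahedra, obtained by subdividing the Epstein--Penner decomposition. Let $\G$ be the algebraic set over $\Q$, in the torus with coordinates
\[
(M_1,L_1,\dots,M_k,L_k,z_1,z_1',\dots,z_n,z_n'),
\]
defined by $z_a+z_a'=1$, the edge equations, and the expressions for the meridian and longitude holonomies $M_i,L_i$. The last two kinds of equations are monomial up to sign.

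Let $\Log$ be the coordinatewise logarithm of the absolute value, and let $u_i,v_i,r_a,r_a'$ be the corresponding coordinates on $\R^{2k+2n}$. The monomial equations define a rational subspace $W$ containing $\Log\G$, on which the $r_a,r'_a$ determine the other coordinates. A vector $b\in\Z^{2k}$ is viewed as a linear form in the $u_i,v_i$, and $P^b$ is the value at $P$ of the corresponding monomial. Thus $P^{s_i}=M_i^{p_i}L_i^{q_i}$. Put $\omega=\sum_i u_i\wedge v_i$.

We use the following standard facts \cite{Th,NZ,Neu,PP,MR}.\footnote{Flat tetrahedra are allowed. Near the complete structure, a point of $\G$ amounts to a conjugacy class of representations together with a fixed point for each peripheral subgroup. The $z_a$ are cross-ratios of translates of these fixed points.}

\medskip
(i) The complete structure $c$ is a smooth point of $\G$. The component $X$ through it, the holonomy variety, has dimension $k$. The forms $d\log M_i$, $d\log L_i$ identify the tangent space at a point $P$ near $c$ with a subspace $T_P\subset\C^{2k}$, and $T_c=\{v_i=\tau_iu_i\}$ with $\im\tau_i>0$. Hence, on a small neighborhood $\Sigma$ of $c$,
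\begin{equation}\label{pos}
\omega(\re\xi,\im\xi)\gg|\xi|^2\qquad(P\in\Sigma,\ \xi\in T_P).
\end{equation}

(ii) For $S_0$ large, $M(s)$ corresponds to an algebraic point $P\in\Sigma$, the Dehn filling point, with $M_i=t_i^{q_i}$ and $L_i=t_i^{-p_i}$. Here $t_i$ is a monomial in $M_i,L_i$, and $\big|\log|t_i|\big|\asymp|s_i|^{-2}$ is the length of the $i$th core. All other primitive closed geodesics have length $\gg1$. For an unfilled cusp we put $s_i=(1,0)$ and $t_i=1$, so that the formulas for $M_i,L_i$ still hold.

(iii) The degree $D=[\Q(P):\Q]$ satisfies $D\asymp\deg M(s)$. Indeed, $\Q(P)$ contains the invariant trace field, over which the trace field has bounded degree. Conversely, the representation and the fixed points can be defined over an extension of the trace field of bounded degree.

(iv) (Neumann--Zagier) On $W$ we have
\begin{equation}\label{nz}
\omega=\pm2\sum_a r_a\wedge r_a'.
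\end{equation}

\medskip
Replacing $z_a$ by $1/(1-z_a)$ replaces $(r_a,r'_a)$ by $(-r_a',r_a-r_a')$ and preserves \eqref{nz}. So at any given point of $\G$, one of the $3^n$ resulting labelings satisfies $|z_a|\le\min(1,|1-z_a|)$ for all $a$. We call it \emph{adapted} to the point. In this labeling,
\begin{equation}\label{adapt}
|z_a|\le1,\qquad|1-z_a|\ge1/2,\qquad|r_a'|\le2|z_a|.
\end{equation}

\subsection{Results on heights}
We need Theorem \ref{jeon} in the following form.

\begin{theorem}[Jeon]\label{cone}
If $\Sigma$ is small enough, then for all algebraic $P'\in\Sigma$ and all nonzero $s_1,\dots,s_k\in\Z^2$,
\[
h(P')\ll1+\sum_i h(P'^{\,s_i})/|s_i|.
\]
\end{theorem}

\begin{proof}
Lemmas 3.9 and 3.10 of \cite{J2} and the induction that follows them give $\epsilon>0$ with this property: the height is bounded on the points of $\Sigma$ of the form $P_1P_2$, where $P_1^{s_i}=1$ for some nonzero $s_1,\dots,s_k$ and $h(P_2)\le\epsilon(1+h(P_1))$.

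Choose $\theta_i$ with $\theta_i^{|s_i|^2}=P'^{\,s_i}$. Let $P_2$ have $M_i=\theta_i^{p_i}$, $L_i=\theta_i^{q_i}$ and all other coordinates $1$, and put $P_1=P'P_2^{-1}$. Either the property applies to $P'$, or $h(P')\ll h(P_2)\ll\sum h(P'^{\,s_i})/|s_i|$.
\end{proof}

In particular, a Dehn filling point satisfies
\begin{equation}\label{ht}
h(P)\ll1,\qquad h(t_i)\ll1/|s_i|.
\end{equation}
The next result extends theorems of Dobrowolski, Amoroso--David and Amoroso--Zannier.

\begin{theorem}[Delsinne {\cite[Th\'eor\`eme 1.6]{Del}}]\label{del}
For each $e\ge1$ there is $C>0$ such that any multiplicatively independent algebraic numbers $\alpha_1,\dots,\alpha_e$ satisfy
\[
h(\alpha_1)\cdots h(\alpha_e)\ge C^{-1}d^{-1}(\log3d)^{-C},\qquad d=[\Q^{\rm ab}(\alpha_1,\dots,\alpha_e):\Q^{\rm ab}].
\]
\end{theorem}

Let $\|\Psi\|$ be the sum of the absolute values of the coefficients of a polynomial $\Psi$. The following is Zhang's inequality on the essential minimum \cite{Zh} in the case of a plane curve, whose normalized height is the logarithmic Mahler measure of its equation (see \cite{AD}).

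\begin{theorem}[Zhang]\label{zhang}
If an irreducible polynomial $\Psi$ in two variables over $\Z$ has infinitely many zeros in $(\overline\Q{}^*)^2$ of height at most $h_0$, then $\log\|\Psi\|\ll(1+h_0)\deg\Psi$, with an absolute constant.
\end{theorem}

\subsection{A mean square form of Dimitrov's theorem}

\begin{lemma}\label{sz}
There is an absolute $c_0>0$ such that every nonzero algebraic integer $t$ of degree $d$ which is not a root of unity satisfies $\langle(\log^+|t|)^2\rangle\ge c_0d^{-2}$.
\end{lemma}

\begin{proof}
The power series below is Dimitrov's; only the capacity estimate differs from \cite{Dim}. If $t^2$ has degree $d/2$, the assertions for $t$ and $t^2$ are equivalent. So we may assume that $t^2$ has degree $d$.

Put $m=2d$, and list the squares and the fourth powers of the conjugates of $t$ as $\beta_1,\dots,\beta_m$. By \cite[Proposition 2.2 and Lemma 2.3]{Dim}, the function $\prod_j(1-\beta_j/z)^{1/2}$ lies in $\Z[[1/z]]$ and is not rational. It is holomorphic outside $\mathcal K=\bigcup_j[0,\beta_j]$, so P\'olya's rationality theorem gives $\operatorname{cap}\mathcal K\ge1$. Put $\ell_j=(|\beta_j|-1)_+$. We may assume that all $\ell_j\le1$, and then it suffices to prove $\sum\ell_j^2\gg1/m$.

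Let $\mu$ be the equilibrium measure of $\mathcal K$ and $\mu_0$ that of the unit circle. The logarithmic energy of $\mu_0-\mu$ is
\[
\mathcal I=-\log\operatorname{cap}\mathcal K+2\int\log^+|z|\,d\mu\le2\int\log^+|z|\,d\mu.
\]
For a compactly supported Lipschitz function $\phi$, the Cauchy--Schwarz inequality for the Dirichlet integral gives $2\int\phi\,d(\mu_0-\mu)\le\mathcal I+\frac1{2\pi}\int|\nabla\phi|^2$. So if $\phi\le-\log^+|z|$ on $\mathcal K$, then
\begin{equation}\label{energy}
2\int\phi\,d\mu_0\le\frac1{2\pi}\int|\nabla\phi|^2.
\end{equation}

Divide the plane into $2m$ equal open sectors at $0$. At least $m$ of them miss $\mathcal K$; let $\zeta_1,\dots,\zeta_m$ be the unit vectors bisecting $m$ such sectors. The open disc of radius $1/m$ about $\zeta_j$ lies in its sector. Take $\phi=\phi_1-\phi_2$, where
\[
\phi_1=\frac1{2\pi}\sum_j\Big(\frac1m-|z-\zeta_j|\Big)_+,\qquad
\phi_2=\max_j\Big(2\ell_j-\Big|z-\frac{\beta_j}{|\beta_j|}\Big|\Big)_+.
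\]
On $\mathcal K$ we have $\phi_1=0$ and $\phi_2\ge\log^+|z|$. Also
\[
\int\phi_1\,d\mu_0\ge\frac1{4\pi^2m},\qquad\int|\nabla\phi_1|^2=\frac1{4\pi m},\qquad
\int\phi_2\,d\mu_0+\int|\nabla\phi_2|^2\ll\sum\ell_j^2.
\]
Since $|\nabla\phi|^2\le2|\nabla\phi_1|^2+2|\nabla\phi_2|^2$, inequality \eqref{energy} gives $\frac1{2\pi^2m}\le\frac1{4\pi^2m}+O(\sum\ell_j^2)$.
\end{proof}

\subsection{A second moment bound on curves}
Let $Y\subset\G$ be a complex algebraic curve, possibly reducible. We integrate on its normalization. A real linear form $\ell$ defines a harmonic function $\ell\circ\Log$ on $Y$, again written $\ell$. Let $\partial\ell$ denote the holomorphic $1$-form with real part $d\ell$. At the punctures it has at most simple poles, with real residues. Let $\deg\ell$ be half the sum of the absolute values of these residues.

This is a seminorm in $\ell$. For integral $\ell$ it is the degree on $Y$ of the corresponding monomial. By Stokes' theorem, $|\partial\ell|$ has integral $2\pi\deg\ell$ over almost every level set of $\ell$. So for $F\ge0$,
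\begin{equation}\label{coarea}
\int_YF(\ell)\,|\partial\ell|^2=2\pi\deg\ell\int_\R F.
\end{equation}
Let $\nu$ be the finite measure on $\C$ with density $\big(|z|\,|1-z|\,(1+|z|)\big)^{-1}$. The substitution $z\mapsto1/(1-z)$ changes it by a bounded factor.

\begin{lemma}\label{moment}
Let $W'\subset W$ be a subspace containing $\Log Y$, and let $x,y$ be real linear forms with $\omega=x\wedge y$ on $W'$. Suppose $y$ is nonconstant on each component of $Y$. Then
\[
\int_{Y\cap\{y=0\}}x^2\,|\partial y|\ \ll\ \deg x+\sum_a\int_Y|x|\,z_a^*\nu,
\]
with a constant depending only on $n$.
\end{lemma}

\begin{proof}
Let $G$ be the conformal length element with area form $G^2=\sum_az_a^*\nu$, and put $\vartheta=\im(x\,\partial y-y\,\partial x)$.\footnote{Up to a constant factor, $\vartheta$ is the differential of the volume function; see \cite{NZ,CCGLS}.} This form is closed, since $d\vartheta=\im(\partial x\wedge\partial y)=0$. We first estimate it pointwise.

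Fix $p\in Y$, use a labeling adapted to $p$, and put $\epsilon_a=|z_a(p)|^{1/2}$. Define a norm on $W'$ and on $W'\otimes\C$ by
\[
\|w'\|_p=\max_a\max\big(\epsilon_a|r_a(w')|,\ \epsilon_a^{-1}|r_a'(w')|\big).
\]
By \eqref{nz}, $|\omega(w',w'')|\ll\|w'\|_p\|w''\|_p$. Let $w=\Log p$, and let $\xi\in W'\otimes\C$ be a tangent vector to $Y$ at $p$ in logarithmic coordinates. By \eqref{adapt}, $\|w\|_p\le2$ and $\|\xi\|_p\ll G(\xi)$. Since $\vartheta(\xi)=\im\omega(w,\xi)$, we get $|\vartheta|\ll G$.

Let $\Theta=\Theta(p)$ be the dual norm of $x$, so that $\Theta\ge|x(w)|/2$. Choose $w'\in W'$ with $\|w'\|_p=1$ and $x(w')=\Theta$. As $\omega=x\wedge y$, we have the identity
\[
x(w')\,\omega(w,\xi)=x(w)\,\omega(w',\xi)+\omega(w,w')\,x(\xi).
\]
It gives $|\vartheta|\ll(|x|G+|\partial x|)/\Theta$, and therefore
\begin{equation}\label{point}
|dx\wedge\vartheta|\ll\frac{x^2G^2+|\partial x|^2}{\Theta}\ll|x|\,G^2+\frac{|\partial x|^2}{\Theta}.
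\end{equation}

Next we bound $\Theta$ from below. By duality, $\Theta$ is the minimum of $\sum(|\alpha_a|\epsilon_a^{-1}+|\alpha_a'|\epsilon_a)$ over all expressions $x=\sum(\alpha_ar_a+\alpha_a'r_a')$ valid on $W'$. As in any linear program, the minimum is attained by an expression in which the forms that occur are linearly independent on $W'$. Such an expression is determined by the labeling and by the set of forms that occur. So the absolute values of its nonzero coefficients lie in a set $\mathcal A$ which has at most $2n\cdot12^n$ elements and \emph{does not depend on $p$}.

Suppose $x(w)\ne0$. At $w$, some term of the minimizing expression has absolute value at least $|x(w)|/2n$. Let $\alpha\in\mathcal A$ be the absolute value of its coefficient, and put $\rho=|x(w)|/(4n\alpha)$.
\begin{itemize}
\item If the term is $\alpha_ar_a$, then $\log(1/\epsilon_a)\ge\rho$. So $\Theta\ge\alpha/\epsilon_a\ge\alpha e^{\rho}$.
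\item If the term is $\alpha_a'r_a'$, then $1\ge\epsilon_a^2\ge\rho$ by \eqref{adapt}. So $\Theta\ge\alpha\epsilon_a\ge\alpha\sqrt\rho$.
\end{itemize}
Let $F(\rho)=e^{-\rho}+\rho^{-1/2}\mathbf 1_{\rho\le1}$, which is integrable on $(0,\infty)$. In both cases
\[
\frac1\Theta\le\sum_{\alpha\in\mathcal A}\frac1\alpha F\Big(\frac{|x|}{4n\alpha}\Big).
\]
The integral of each summand with respect to $x\in\R$ is independent of $\alpha$. So \eqref{coarea} gives $\int_Y|\partial x|^2/\Theta\ll\deg x$.

Finally, apply Stokes' theorem to $x\vartheta$ on $\{y<0\}$. Along $\{y=0\}$, with the boundary orientation, $x\vartheta=x^2|\partial y|$. The punctures contribute nothing, because in a local parameter $\zeta$ we have $|x\vartheta|\ll|x|G=O\big(|\zeta|^{-1/2}\log(1/|\zeta|)\big)|d\zeta|$. Hence $\int_{y=0}x^2|\partial y|\le\int_Y|dx\wedge\vartheta|$, and \eqref{point} finishes the proof.
\end{proof}

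\subsection{Conjugates of a point on a plane curve}
The next lemma is a one-sided, quantitative form of the equidistribution of small points. Its proof uses the method of small sections from \cite{SUZ,Yuan} in an elementary form, which keeps track of the dependence on the curve.

\begin{lemma}\label{equi}
Let $\Phi=a_0(g)f^d+\dots+a_d(g)\in\Z[f,g]$ be irreducible, with $d\ge1$, $\deg_g\Phi\le m$, $m\ge1$ and $\log\|\Phi\|\le H$. Suppose that $\pm a_0$ is a product of cyclotomic polynomials and a power of $g$. Let $f_1(\zeta),\dots,f_d(\zeta)$ be the roots of $\Phi(\cdot,\zeta)$, and put
\[
I(T)=\frac1{2\pi d}\int_0^{2\pi}\sum_j\big(\log|f_j(e^{i\theta})|-T\big)_+\,d\theta.
\]
Let $K\ge m$ and $\lambda\ge1$ be integers. Let $(f_0,g_0)$ be a zero of $\Phi$ whose coordinates are algebraic integers, with $[\Q(f_0,g_0):\Q]>(d+m)(2K\lambda+d)$. Then for all $T\ge0$,
\[
\big\langle(\log|f_0|-T)_+\big\rangle\le2I(T)+O(\mathcal E),
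\]
where the constant is absolute and
\[
\mathcal E=Kh(g_0)+\frac{d\,(H+h(f_0))}\lambda+\Big(\frac{m^2}K+\frac{dm}\lambda\Big)\log(2dK\lambda).
\]
\end{lemma}

\begin{proof}
We may take $m$ to be an integer. Put $N=K\lambda$ and $N'=N+m\lambda\le2N$. Let $A(g)$ be the matrix of multiplication by $a_0f$ modulo $\Phi$ in the basis $1,f,\dots,f^{d-1}$. Its nonzero entries are among the $\pm a_j$. For a polynomial $F$ with $\deg_fF<d$ and $\deg_gF<N$, put
\[
F_0=a_0^\lambda F,\qquad F_1=A^\lambda F,\qquad q(F)=|F_0|^2+e^{-2\lambda T}|F_1|^2,
\]
where $|\cdot|$ is the Euclidean norm of the coefficients. Both $F_0$ and $F_1$ have degree less than $N'$ in $g$, and $F_1\equiv f^\lambda F_0$ modulo $\Phi$. We estimate the determinant of the Hermitian form $q$.

Fix a generic $\theta$ and apply Parseval's identity on the $N'$ solutions of $\zeta^{N'}=e^{i\theta}$. It exhibits $q$ as the restriction, to a subspace of codimension $dm\lambda$, of the direct sum of the forms
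\[
|a_0(\zeta)|^{2\lambda}\big(1+(U_\zeta^\lambda)^*U_\zeta^\lambda\big),\qquad U_\zeta=e^{-T}A(\zeta)/a_0(\zeta).
\]
Their eigenvalues are at least $\varpi^{2\lambda}$, where $\varpi=\min(1,\min_\zeta|a_0(\zeta)|)$. By interlacing,
\begin{equation}\label{det}
\det q\le\varpi^{-2dm\lambda^2}\prod_\zeta|a_0(\zeta)|^{2d\lambda}\det\big(1+(U_\zeta^\lambda)^*U_\zeta^\lambda\big).
\end{equation}

Conjugate $U_\zeta$ unitarily to upper triangular form, with the diagonal entries $e^{-T}f_j(\zeta)$ in order of decreasing modulus. All entries have modulus at most $\kappa=de^H/\varpi$. An entry in row $j$ of $U_\zeta^\lambda$ is a sum of at most $(2\lambda)^d$ products. Each product has fewer than $d$ off-diagonal factors, and its diagonal factors have index at least $j$. So the entry has modulus at most $(2\lambda\kappa)^d\max(1,e^{-T}|f_j(\zeta)|)^\lambda$. Hadamard's inequality, applied to $1+U_\zeta^\lambda(U_\zeta^\lambda)^*$, gives
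\[
\log\det\big(1+(U_\zeta^\lambda)^*U_\zeta^\lambda\big)\le2\lambda\sum_j(\log|f_j(\zeta)|-T)_++O\big(d^2\log(2\lambda\kappa)\big).
\]

Now take logarithms in \eqref{det} and average over $\theta$. The terms $\log|a_0(\zeta)|$ contribute $0$. A nonzero root $\alpha$ of $a_0$ satisfies $|\alpha-\zeta|\ge|\alpha^{N'}-e^{i\theta}|/N'$, so the average of $\log(1/\varpi)$ is $O(m\log 2N')$. We obtain
\[
\frac{\log\det q}{2\lambda dN}\le2I(T)+O(\mathcal E).
\]

By Minkowski's theorem, some nonzero $F$ with integer coefficients has $q(F)\le dN(\det q)^{1/dN}$. The polynomial $F_0$ is coprime to $\Phi$. So B\'ezout's theorem and the hypothesis on the degree show that the algebraic integer $\gamma=F_0(f_0,g_0)$ is nonzero. Since $F_1(f_0,g_0)=f_0^\lambda\gamma$, in every complex embedding
\[
|\gamma|\max(1,e^{-T}|f_0|)^\lambda\le\big(dN'q(F)\big)^{1/2}\max(1,|g_0|)^{N'}\max(1,|f_0|)^d.
\]
Take logarithms, average over the embeddings, use $\langle\log|\gamma|\rangle\ge0$, and divide by $\lambda$.
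\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Fix $\Sigma$ as in \eqref{pos} and Theorem \ref{cone}, and then $S_0$ as in (ii). Let $P$ be a Dehn filling point of degree $D$, with at least one cusp filled. Put
\[
x_i=\frac{q_iu_i-p_iv_i}{|s_i|},\qquad y_i=\frac{p_iu_i+q_iv_i}{|s_i|},\qquad\text{so that}\quad\omega=\sum_ix_i\wedge y_i.
\]
Let $\Lambda=\{b\in\Z^{2k}:P^b=1\}$, and write its rank as $2k-e$. Let $b_1,\dots,b_{2k-e}$ be independent vectors realizing its successive minima. Let $V_j\subset\R^{2k}$ be the common kernel of $b_1,\dots,b_j$, and put $E=V_{2k-e}$.

Since $s_i\in\Lambda$, the forms $y_i$ and $\omega$ vanish on $E$. On $E$, the linear form of the monomial $t_i$ equals $x_i/|s_i|$. For each conjugate $P^\sigma$ of $P$, the vector $\Log P^\sigma$ projects into $E$.

The first half of the next proof follows the method of Bombieri, Masser and Zannier \cite{BMZ}. Related methods were applied to Dehn filling points in \cite{AJ}.

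\begin{lemma}\label{rel}
There is an index $j_0\geq0$ such that $|b_j|\ll(\log3D)^{O(1)}$ for $j\le j_0$, and such that the following hold for $j_0\le j\le2k-e$ and $\delta=2k-e-j$.
\begin{enumerate}
\item The space $T_P\cap(V_j\otimes\C)$ has dimension $\delta$.
\item There is a set $B$ of $\delta$ cusps such that the $t_i$ $(i\in B)$ are multiplicatively independent, and the $y_i$ $(i\in B)$ are linearly independent on $V_j$ with common kernel $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group generated by the $t_i$ is isomorphic to $\Z^{2k}/\Lambda$ and has rank $e\geq 1$. Let $N$ be the order of its torsion subgroup. Modulo torsion it has a basis $\alpha_1,\dots,\alpha_e$ which is reduced for the norm given by the height, so that $h(\prod\alpha_l^{a_l})\gg\sum|a_l|h(\alpha_l)$ (see \cite{BMZ}). By \eqref{ht}, the exponent of $\alpha_l$ in each $M_i$ and $L_i$ is $O(1/h(\alpha_l))$. Hence $\Lambda$ has covolume $O(N/\prod h(\alpha_l))$.

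We have $[\Q^{\rm ab}(P):\Q^{\rm ab}]\le D/\varphi(N)$ and $N/\varphi(N)\ll\log3D$. So Theorem \ref{del} and Minkowski's second theorem give
\begin{equation}\label{cov}
\prod_j|b_j|\ll D(\log3D)^{O(1)}.
\end{equation}

Call $j$ \emph{essential} if $b_j$ does not vanish on $T_P\cap(V_{j-1}\otimes\C)$. By \eqref{pos}, $T_P\cap(E\otimes\C)=0$, so there are exactly $k$ essential indices. The corresponding $k$ monomial equations cut out a subset of $\G$ in which $P$ is isolated. The conjugates of $P$ are then isolated too, and B\'ezout's theorem gives $D\ll\prod_{j\text{ essential}}|b_j|$. By \eqref{cov}, $|b_j|\ll(\log3D)^{O(1)}$ for every inessential $j$. Let $j_0$ be the last inessential index, or $0$ if there is none. This proves the bound on the $b_j$, and (1).

Let $V'\subset V_j$ consist of the real parts of the vectors in $T_P\cap(V_j\otimes\C)$. By \eqref{pos}, $V'$ has dimension $2\delta$ and $\omega$ is nondegenerate on it. The space $E$ is isotropic and has codimension $\delta$ in $V_j$, so $\dim(V'\cap E)=\delta$. Choose a basis $w_1,\dots,w_\delta$ of $V'\cap E$ and vectors $w_1',\dots,w'_\delta\in V'$ such that the matrix
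\[
\omega(w_l,w'_{l'})=\sum_ix_i(w_l)\,y_i(w'_{l'})
\]
is invertible. By the Cauchy--Binet formula, there is a set $B$ of size $\delta$ such that the $x_i$ $(i\in B)$ are independent on $E$ and the $y_i$ $(i\in B)$ are independent on $V_j$. A multiplicative relation among these $t_i$ would give a linear relation among these $x_i$ on $E$. This proves (2).
\end{proof}

Number the cusps so that $S=|s_1|$. To prove $D\gg S$, we may assume that $S$ is large and $D\le S$. We may also assume that $t_1$ is a unit, since otherwise $\log2\le Dh(t_1)\ll D/S$. By \eqref{ht} and Theorem \ref{del} for $t_1$, we have $D\ge S^{1/2}$.

Put $R=S^\eta$, where $\eta=\eta(M)>0$ is small and will be fixed at the end. Exponents written $O(1)$ depend only on $M$, and \emph{not on $\eta$}. We take $S$ large in terms of $M$ and $\eta$. Let $j$ be the number of $b_l$ with $|b_l|\le R$, so that $j\ge j_0$. Put $V=V_j$, and let $W'\subset W$ be the preimage of $V$ under the projection to $\R^{2k}$.

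\begin{lemma}\label{curve}
The point $P$ is a smooth point of a curve $Y\subset\G$, irreducible over $\Q$, on which the monomials $b_1,\dots,b_j$ equal $1$. The sum $\Delta$ of the degrees of the coordinate functions on $Y$ is at most $R^{O(1)}$. Moreover, there are linear forms $x,y$ of norm $1$ on $\R^{2k}$ such that:
\begin{enumerate}
\item On $V$ we have $\omega=x\wedge y$ and $y_i=\gamma_iy$, where $\sum\gamma_i^2=1$. Also $E=V\cap\{y=0\}$.
\item No nontrivial linear combination of $x$ and $y$ is constant on $Y$ near $P$.
\item On $E$ we have $x=\beta x_1$, where $|\beta|\gg1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vector of $\Lambda$ of norm at most $R$ vanishes on $V$. So if $y_i$ does not vanish on $V$, then $|s_i|>R$, and $h(t_1)h(t_i)\ll S^{-1-\eta}$. As $D\le S$, Theorem \ref{del} shows that
\begin{equation}\label{dep}
t_1\text{ and }t_i\text{ are multiplicatively dependent whenever }y_i|_V\ne0.
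\end{equation}
Since $t_1$ is not a root of unity, Lemma \ref{rel}(2) forces $\delta\le1$.

Consider the subset of $\G$ on which the monomials $b_1,\dots,b_j$ equal $1$. By B\'ezout's theorem, the degrees of its components add up to at most $R^{O(1)}$. Since $D\ge S^{1/2}$ and $\eta$ is small, $P$ is not isolated in this set. The Zariski tangent space at $P$ has dimension at most $\delta$. Hence $\delta=1$ and the set is a smooth curve near $P$. Let $Y$ be its component over $\Q$ through $P$.

Now $E$ is a hyperplane of $V$, and it is the common kernel of the $y_i$ on $V$. So there is a unit vector $(\gamma_i)$ such that $y_i=\gamma_iy$ on $V$, where $y=\sum\gamma_iy_i$. With $x=\sum\gamma_ix_i$ we get (1).

Choose a unit tangent vector $\xi$ to $Y$ at $P$ with $y(\re\xi)=0$. By \eqref{pos},
\[
x(\re\xi)\,y(\im\xi)=\omega(\re\xi,\im\xi)\gg1.
\]
This proves (2). By \eqref{dep}, $x$ is a multiple $\beta x_1$ of $x_1$ on $E$. Since $\re\xi\in E$, the last display gives $|\beta|\gg1$.
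\end{proof}

\begin{lemma}\label{uniform}
The curve $Y$ contains infinitely many algebraic points of height $O(1)$. Moreover, $\deg y\gg\Delta$ and $\sum_a\int_Y|x|\,z_a^*\nu\ll\Delta$.
\end{lemma}

\begin{proof}
The last relation $b_{j+1}$ restricts to a nonzero multiple of $y$ on $V$. So its monomial is nonconstant on $Y$ near $P$, and it equals $1$ at $P$. It is therefore a root of unity at infinitely many points $P'\in Y\cap\Sigma$. At these points every $P'^{\,s_i}$ is a root of unity, and Theorem \ref{cone} gives $h(P')\ll1$.

The nonempty open subset $Y\cap\Sigma$ of $Y$ also contains algebraic points $P'$ with $h(P')\to\infty$. By the quasi-equivalence of heights on a curve, $h(P'^{\,s_i})/h(P')$ tends to $|s_i|\deg y_i/\Delta$. So Theorem \ref{cone} gives $\Delta\ll\sum\deg y_i\ll\deg y$.

For the last assertion, it suffices to bound $\int_Y\log^+|F|\,z^*\nu$, where $z=z_a$ is nonconstant and $F$ is one of the $M_i^{\pm1},L_i^{\pm1}$. Let $\Psi(z,F)=0$ be the irreducible equation over $\Z$ of the image of $Y$, and let $N$ be the degree of $Y$ over this image. Then $N\deg\Psi\le\Delta$. By the first assertion and Theorem \ref{zhang}, $\log\|\Psi\|\ll\deg\Psi$.

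Let $a(z)\in\Z[z]$ be the leading coefficient of $\Psi$ in $F$. The Mahler measure of a polynomial is at most the sum of the absolute values of its coefficients. So the sum of $\log^+|F|$ over a generic fiber of $z$ is at most
\[
N\big(\log\|\Psi\|+\deg\Psi\cdot\log^+|z|-\log|a(z)|\big).
\]
The integral $\int\log^+|z|\,d\nu$ is finite, and $\int\log|z-\alpha|\,d\nu$ is bounded below uniformly in $\alpha\in\C$. Integrating against $\nu$ therefore gives $O(N\deg\Psi)=O(\Delta)$.
\end{proof}

We also need a crude bound for each individual conjugate.

\begin{lemma}\label{sup}
Every conjugate $P^\sigma$ satisfies $|x(\Log P^\sigma)|\le R^{O(1)}$.
\end{lemma}

\begin{proof}
Put $w=\Log P^\sigma$, so that $y(w)=0$. Use a labeling adapted to $P^\sigma$, and let $J=\{a:|z_a|>S^{-2}\}$. Let $W''\subset W'$ be the subspace on which all the $r_a'$ and the $r_a$ with $a\in J$ vanish. It is defined in $\R^{2k+2n}$ by integral forms of norm $O(R)$, each of which is $O(\log S)$ at $w$.

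If $x$ vanishes on $W''$, then by Cramer's rule it is a combination of these forms with coefficients at most $R^{O(1)}$ in absolute value. The bound follows.

Otherwise there is an integer vector $w'\in W''$ of norm at most $R^{O(1)}$ with $x(w')\ne0$. Suppose $y(w')=0$. Then $w'$ projects into $E$ and $x_1(w')\ne0$. So the first two coordinates of $w'$ form a nonzero integer multiple of $(q_1,-p_1)$, and $S\le R^{O(1)}$, which is false. Hence some $y_i(w')$ is nonzero, and $|y(w')|\ge|y_i(w')|\ge1/S$. By \eqref{nz} and \eqref{adapt},
\[
\frac{|x(w)|}S\le|\omega(w,w')|=2\Big|\sum_{a\notin J}r_a'(w)\,r_a(w')\Big|\le\frac{R^{O(1)}}{S^2}.\qedhere
\]
\end{proof}

We now project $Y$ to a plane curve. The space $V$ is spanned by integer vectors of norm at most $R^{O(1)}$. Choose two of them, $w_1$ and $w_2$, with $\omega(w_1,w_2)\ne0$. On $V$, the integral forms $\chi_l=\omega(w_l,\cdot)$ equal $x(w_l)y-y(w_l)x$. The matrix expressing $\chi_1,\chi_2$ in terms of $x,y$ has a nonzero integer determinant, so both it and its inverse have norm at most $R^{O(1)}$. Hence one of $\pm\chi_1,\pm\chi_2$ restricts on $V$ to
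\[
\chi=\alpha x+\alpha'y,\qquad\alpha\beta>0,\qquad|\alpha|\ge R^{-O(1)},\qquad|\alpha|,|\alpha'|\le R^{O(1)}.
\]

Let $K=\lceil R^A\rceil$, where $A=A(M)$ is large. Exponents $O(1)$ will not depend on $A$ either. By the pigeonhole principle, some nontrivial combination of $\chi_1,\chi_2$, with integer coefficients at most $K^2$ in absolute value, restricts on $V$ to
\[
\psi=\mu x+\mu'y,\qquad|\mu|\le R^{O(1)}K^{-2}.
\]
The bound on the inverse matrix gives $|\mu|+|\mu'|\ge R^{-O(1)}$. So $|\mu'|\ge R^{-O(1)}$ if $A$ is large.

Let $f$ and $g$ be the monomials of $\chi$ and $\psi$. By Lemma \ref{curve}(2) they are nonconstant on the geometric component of $Y$ through $P$, and hence on all its conjugates. Let $\Phi=a_0(g)f^d+\cdots$ be the irreducible polynomial over $\Z$ which relates them on $Y$. The next lemma and its proof by tame symbols are modeled on the corresponding facts for $A$-polynomials \cite{CCGLS,CL}.

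\begin{lemma}\label{cyclo}
Up to sign, $a_0$ is a product of cyclotomic polynomials and a power of $g$.
\end{lemma}

\begin{proof}
A monomial whose linear form vanishes on $W'$ is a root of unity in the function field $\Q(Y)$. On $W'$, the form $\chi\wedge\psi$ is a rational multiple of $\omega$. So by \eqref{nz}, the symbol $\{f,g\}\in K_2(\Q(Y))\otimes\Q$ is a multiple of $\sum\{z_a,1-z_a\}=0$. Thus all tame symbols of $\{f,g\}$ are roots of unity.

Let $\mathfrak p\ne\pm g$ be a prime element of $\Z[g]$ dividing $a_0$. Since $\mathfrak p$ does not divide $\Phi$, the $\mathfrak p$-adic valuation of $\Q(g)$ has an extension to $\Q(Y)$ which is negative on $f$. This valuation is zero on $g$, so the tame symbol there is a nonzero power of the residue of $g$. Hence $g$ is a root of unity modulo $\mathfrak p$. This excludes the rational primes, and shows that $\pm\mathfrak p$ is cyclotomic.
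\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Lemma \ref{equi} to $\Phi$ and $(f_0,g_0)=(f(P),g(P))$, with $\lambda=K^7$.

On $E$, the forms $\chi$ and $\psi$ are $\alpha\beta S$ and $\mu\beta S$ times the form of $t_1$. So these two numbers are rational, and up to roots of unity $f_0=t_1^{\alpha\beta S}$ and $g_0=t_1^{\mu\beta S}$. Thus $f_0$ and $g_0$ are units. By \eqref{ht},
\[
h(f_0)\le R^{O(1)},\qquad h(g_0)=|\mu/\alpha|\,h(f_0)\le R^{O(1)}K^{-2}.
\]
We have $d\le\deg\psi\le R^{O(1)}K^2$, and we may take $m=\deg\chi\le R^{O(1)}$. By Lemma \ref{uniform} and Theorem \ref{zhang}, we may take $H=R^{O(1)}K^4$. It follows that
\[
\mathcal E\le R^{O(1)}K^{-1/2}.
\]
Also $[\Q(f_0):\Q]\ge D/m\ge S^{1/2}R^{-O(1)}$, while $(d+m)(2K\lambda+d)\le R^{O(1)}K^{10}$. So the hypotheses of Lemma \ref{equi} hold if $A$ is large and $\eta$ is small in terms of $A$.

By Lemma \ref{sup}, there is $T_0\le R^{O(1)}$ which bounds $\log^+|f_0|$ in every embedding. Integrating the inequality of Lemma \ref{equi} over $0\le T\le T_0$ gives
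\begin{equation}\label{almost}
\big\langle(\log^+|f_0|)^2\big\rangle\le4\int_0^\infty I(T)\,dT+R^{O(1)}K^{-1/2}.
\end{equation}

Put $\tilde y=y+(\mu/\mu')x$, which equals $\psi/\mu'$ on $V$. Then $\omega=x\wedge\tilde y$ on $W'$, and $|\mu/\mu'|\le R^{O(1)}K^{-2}$. Since $\deg x\ll\Delta$, for large $A$ we have $\deg\tilde y\gg\Delta$ by Lemma \ref{uniform}, and $|\chi|\le2|\alpha x|$ on $Y\cap\{\tilde y=0\}$. Pulling the integral $I(T)$ back to $Y$, and then using Lemmas \ref{moment} and \ref{uniform}, we get
\[
2\int_0^\infty I(T)\,dT=\frac1{2\pi\deg\tilde y}\int_{\tilde y=0}(\chi_+)^2\,|\partial\tilde y|
\ll\frac{\alpha^2}\Delta\int_{\tilde y=0}x^2\,|\partial\tilde y|\ll\alpha^2.
\]

Now fix $A$ so large that, in addition, the last term of \eqref{almost} is at most $\alpha^2$. Then fix $\eta$. In every embedding $\log|f_0|=\alpha\beta S\log|t_1|$, where $\alpha\beta>0$ and $|\beta|\gg1$. So \eqref{almost} becomes
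\[
\big\langle(\log^+|t_1|)^2\big\rangle\ll S^{-2}.
\]
The unit $t_1$ has degree at most $D$ and is not a root of unity. By Lemma \ref{sz}, the left side is at least $c_0D^{-2}$. Hence $D\gg S$, and the theorem follows from (iii).
\end{proof}

\section{Proofs of Corollary \ref{sys} and Theorem \ref{count}}\label{last}

By the J\o rgensen--Thurston theory \cite{Th}, the manifolds of volume at most $\mathcal V$ form a compact set in the geometric topology. The fillings of $M$ whose finite coefficients have norm at least $S_0(M)$, including $M$ itself, form a neighborhood of $M$, and closed manifolds are isolated. So apart from finitely many exceptions, each manifold of volume at most $\mathcal V$ is such a filling of one of finitely many cusped manifolds, with at least one cusp filled. It suffices to treat the fillings of a single $M$.

\begin{proof}[Proof of Corollary \ref{sys}]
By (ii), the systole of $M(s)$ is $\gg S^{-2}$. By Theorem \ref{main}, $S\ll\deg M(s)$.
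\end{proof}

The exponent is optimal: if $M$ has one cusp, then the systole of $M(s)$ is $\asymp S^{-2}$ and $\deg M(s)\asymp S$.

\begin{proof}[Proof of Theorem \ref{count}]
For the upper bound, suppose that $\deg M(s)\le d$, and apply Lemma \ref{rel} with $j=j_0$. There are at most $(\log d)^{O(1)}$ possibilities for $V_{j_0}$ and at most $2^k$ for $B$. By \eqref{ht} and Theorem \ref{del},
\[
\prod_{i\in B}|s_i|\ll\prod_{i\in B}h(t_i)^{-1}\ll d(\log d)^{O(1)}.
\]
The number of tuples of at most $k$ nonzero vectors in $\Z^2$ whose norms have product at most $Z$ is $O(Z^2(\log 3Z)^{k-1})$. So there are at most $d^2(\log d)^{O(1)}$ possibilities for $(s_i)_{i\in B}$.

By Lemma \ref{rel}(2), these data determine $E$. In turn, $E$ determines the filling. Indeed, its projection to the $(u_i,v_i)$-plane is zero if the $i$th cusp is unfilled. If the cusp is filled, then $|t_i|\ne1$, and the projection is the line $p_iu_i+q_iv_i=0$.

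For the lower bound, let $M$ be the figure-eight knot complement. Its hyperbolic fillings have volume less than $\mathcal V$, and $\deg M(s)\ll|s|$ by B\'ezout's theorem. So $\gg d^2$ slopes give degree at most $d$. For a long slope the core is the unique shortest geodesic, so an isometry between two such fillings restricts to a homeomorphism of $M$ taking one slope to the other. By Mostow rigidity, each manifold arises from a bounded number of these slopes.
\end{proof}

\end{document}
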